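\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\LP}{LP}

\title{Local Search Meets Round-and-Approx:\\
Asymptotic Ratio $7/6$ for Two-Dimensional Vector Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In two-dimensional vector bin packing, $n$ vectors from $[0,1]^2$ must be divided among as few
bins as possible, so that the vectors in each bin sum to at most $1$ in both coordinates.
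The best known asymptotic approximation ratio is $4/3+\eps$, achieved by a randomized algorithm
of Kulik, Mnich and Shachnai (FOCS 2023). We give a deterministic algorithm with asymptotic ratio
$7/6+\eps$.

We build on the version of the Round-and-Approx framework due to Khan, Sharma and Sreenivas,
which rounds the whole instance in advance and allows sizes to be rounded down. With such a
rounding, one linear program bounds the cost of finishing \emph{every} partial packing of the
large items. We can therefore choose the partial packing by local search instead of random
sampling. The same algorithm gives a $(6/7-\eps)$-approximation for two-dimensional vector
multiple knapsack, for which the previous ratio was about $0.653$.
\end{abstract}

\section{Introduction}

Vector packing is one of the oldest generalizations of bin packing \cite{GGJY76}. It arises
whenever an item consumes several resources at once. A service in a data center needs both
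processing power and memory, and a shipment takes up both weight and volume in a truck.
In each case we want to use few servers or trucks without exceeding either capacity.

Formally, the input is a set $I$ of $n$ items, where item $i$ has a rational size
$v(i)=(v_1(i),v_2(i))\in[0,1]^2$. A set $S\subseteq I$ \emph{fits} into a bin if
$\sum_{i\in S}v(i)\le(1,1)$. The two-dimensional vector bin packing problem (2-D VBP) asks for a
partition of $I$ into the minimum number of sets that fit. In the two-dimensional vector multiple
knapsack problem (2-D VMK), we are also given a number $m$ and a positive integer profit $p(i)$
for each item, and we seek a most profitable subset that can be packed into $m$ bins.

With one resource, bin packing has an asymptotic approximation scheme \cite{FL81}. With two it
has none, unless $\mathrm{P}=\mathrm{NP}$ \cite{Woe97,Ray24}. Work over almost fifty years has
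brought the asymptotic approximation ratio (AAR) for 2-D VBP down to $4/3+\eps$ \cite{KMS23}.
To our knowledge, it has remained open whether any smaller ratio can be achieved.

\subsection{Our Results}

We answer this question and halve the distance to $1$.

\begin{theorem}\label{thm:bp}
For every constant $\eps>0$, a deterministic polynomial-time algorithm packs any 2-D VBP
instance $I$ into at most $(7/6+\eps)\opt(I)+O_\eps(1)$ bins.
\end{theorem}

Our algorithm also works when it has to select the items to be packed.

\begin{theorem}\label{thm:ks}
For every constant $\eps>0$, 2-D VMK has a deterministic polynomial-time
$(6/7-\eps)$-approximation algorithm.
\end{theorem}

Table~\ref{tab} compares these ratios with earlier ones. We do not determine the best possible
AAR for 2-D VBP. If $\mathrm{P}\ne\mathrm{NP}$, it now lies between $600/599$ and $7/6$.

\begin{table}[ht]
\centering
\caption{Approximation ratios, with $\eps$ omitted.}\label{tab}
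\begin{tabular}{|l|c|c|}
\hline & 2-D VBP (AAR) & 2-D VMK\\
\hline Fernandez de la Vega and Lueker \cite{FL81} & $2$ & \\
\hline Bansal, Caprara and Sviridenko \cite{BCS09} & $1+\ln2\approx1.693$ & \\
\hline Bansal, Eli\'a\v{s} and Khan \cite{BEK16} & $3/2$ & \\
\hline Kulik, Mnich and Shachnai \cite{KMS23} & $4/3$ & \\
\hline Cohen, Kulik and Shachnai \cite{CKS23} & & $1-(\ln2)/2\approx0.653$\\
\hline This paper & $7/6\approx1.167$ & $6/7\approx0.857$\\
\hline
\end{tabular}
\end{table}

\subsection{Related Work}

For $d$-dimensional vectors, Garey, Graham, Johnson and Yao \cite{GGJY76} obtained an AAR of
$d+0.7$. Linear grouping improved this to $d+\eps$ \cite{FL81}, and Chekuri and Khanna
\cite{CK04} reached $O(\log d)$ for constant $d$. Sandeep \cite{San21} showed that logarithmic
growth is necessary. For $d=2$, Ray \cite{Ray24} repaired the hardness proof of Woeginger
\cite{Woe97} and obtained the lower bound $600/599$. See \cite{CKPT17} for a survey.

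The Round-and-Approx (R\&A) framework of Bansal, Caprara and Sviridenko \cite{BCS09} samples
some bins from a solution of the configuration LP and passes the remaining items, called the
\emph{residual instance}, to a second algorithm. It gives an AAR of $1+\ln d+\eps$.
Bansal and Khan \cite{BK14} showed, for rectangles, that the second algorithm may be one that
rounds items to a constant number of types. Khan, Sharma and Sreenivas \cite{KSS21} generalized
the framework in order to pack rectangles that also carry weights. We start from their version.

Bansal, Eli\'a\v{s} and Khan \cite{BEK16} obtained the ratio $3/2+\eps$ for 2-D VBP. They observed
that a bin with spare room in one dimension tolerates rounding, and that removing a large item
creates such room. We use both observations. Bins that are nearly filled by two items were
handled by matching. Their paper also claims a ratio of about $1.405$, but Kulik, Mnich and
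Shachnai \cite{KMS23} found a flaw in that analysis. The ratio $4/3+\eps$ of \cite{KMS23}
combines matching with repeated solving and sampling of the configuration LP.

For packing sets of size $h$, local search with swaps of constant size finds a $2/h-\eps$
fraction of the optimum \cite{HS89}. With weights, the guarantee falls to about $1/(h-1)$
\cite{AH98}, and Berman \cite{Ber00} improved it by searching with a modified objective.
In the semi-local optimization of Duh and F\"urer \cite{DF97} for set cover, only the large sets
are chosen by local search, and the rest of the solution is recomputed by matching.
Our algorithm has the same shape, with a linear program in place of the matching.

\subsection{Technical Contribution}

We take three ideas from \cite{KSS21}. First, items are rounded to a constant number of classes
\emph{before} the residual instance is known. Second, sizes may be rounded \emph{down}, provided
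that the packing can be unrounded later. Third, the residual instance is measured by a
\emph{fractional structured} configuration LP, which sees only how much of each class is left.
In \cite{KSS21} these ideas serve to analyze a random residual instance. For 2-D VBP we make
them work for every residual instance, and then we optimize over the choice of that instance.

The algorithm maintains a family $\Mcal$ of bins that are packed with true sizes. It makes small
changes to $\Mcal$ as long as they reduce the cost of $\Mcal$ plus the LP value of the rest.
We smooth the LP value with a quadratic term, a standard device in convex optimization
\cite{Nes05}. At a local optimum, one dual solution then predicts the effect of all small changes.
It gives each large item $i$ a price $w_i$, and a bin $S\in\Mcal$ saves $w(S)-1$.

An informal calculation explains the ratio. Suppose that every optimal bin has $h$ items, all
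close to $(1/h,1/h)$. Any $h-1$ items fit together, so the LP pays at most $h/(h-1)$ per optimal
bin. Local search avoids the surcharge for a $2/h$ fraction of the bins. The resulting ratio
$1+(1-2/h)/(h-1)$ is largest at $h=3$ and $h=4$, where it equals $7/6$.

In general, bins of different sizes and savings block one another, and the bounds for weighted
set packing are too weak. Here rounding down is essential. It guarantees that
$w(S\setminus\{i\})\le1$ for every set $S$ of large items that fits and every $i\in S$. So a bin
with a large saving contains only expensive items. We also charge about $7/6$, rather than $1$,
for each bin in $\Mcal$, which keeps bins with small savings out. Our main lemma
(Lemma~\ref{lem:charge}) shows that these two facts suffice to recover the unweighted bound.

\section{Preliminaries and Notation}

For a function $f$ on items and a set $S$, write $f(S)=\sum_{i\in S}f(i)$. Inequalities between
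vectors hold coordinatewise, and $\|\cdot\|$ is the Euclidean norm. The minimum number of bins
for $I$ is $\opt(I)$. An algorithm has AAR at most $\alpha$ if it uses at most
$\alpha\opt(I)+o(\opt(I))$ bins.

Fix a constant $\delta\in(0,1/2]$ such that $1/\delta$ is an integer, and let $k=2/\delta$.
The notation $O(1)$ hides dependence on $\delta$. An item is \emph{large} if one of its
coordinates exceeds $\delta$, and \emph{small} otherwise. Let $L$ and $T$ be the sets of large
and small items. A set $S$ that fits has $v_1(S)+v_2(S)\le2$, so it contains at most $k$ large
items. Any $1/\delta$ small items fit together.

We need the following standard fact (cf.\ \cite{LST90}).

\begin{lemma}[Proof in Appendix~\ref{app}]\label{lem:vertex}
Suppose that fractions of the items in a set $J$ can be assigned to $N$ bins with given
two-dimensional capacities, so that each item is used at most once in total and the profit is at
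least $P$. Then we can find in polynomial time disjoint sets $J_1,J_2\subseteq J$ and an integral
packing of $J_1$ into these bins, such that $|J_2|\le2N$ and $p(J_1\cup J_2)\ge P$.
\end{lemma}

To treat both problems together, we fix a \emph{target} set $I^*\subseteq I$ and a packing of
$I^*$ into $m$ bins. Each large item has one of $O(1)$ \emph{colors}. The algorithm receives only
a short description of $I^*$, called its profile, which we define next. For 2-D VBP we take
$I^*=I$, $m=\opt(I)$, a single color, and unit profits. The reader may keep this case in mind
until Section~\ref{sec:ks}.

\section{Rounding and Structured Packing}

\subsection{The Subroutine \texttt{round}}

Let $\gamma=\delta^2/k$ and $\eta=\delta\gamma/k$. Both are reciprocals of integers.
Let $L^*=L\cap I^*$ and $s=\lfloor\eta|L^*|\rfloor+1$. Since $|L^*|\le km$,
\begin{equation}\label{eq:s}
s\le\delta\gamma m+1.
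\end{equation}
For $j\in\{1,2\}$, let $\prec_j$ order the large items by increasing $v_j$, with ties broken by
index. List $L^*$ in this order, and call the items in positions $1,s+1,2s+1,\dots$ the
\emph{$j$-leaders}. There are at most $1/\eta$ of them. The $j$-leader \emph{of} a large item $i$
is the last $j$-leader $i'$ with $i'\preceq_j i$. A large item that lacks a $1$-leader or a
$2$-leader is not in $I^*$, and we delete it from $L$.

A \emph{$j$-group} consists of all large items with the same $j$-leader. It contains at most $s$
items of $L^*$. We round each coordinate of a large item $i$ in two ways:
\begin{itemize}
\item $\underline v_j(i)$ is the $j$th coordinate of the $j$-leader of $i$;
\item $\overline v_j(i)$ is $v_j(i)$ rounded up to a multiple of $\gamma$.
\end{itemize}
Thus $\underline v_j(i)\le v_j(i)\le\overline v_j(i)\le1$. Two large items are in the same
\emph{class} if they have the same color, the same two leaders, and the same values
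$\overline v_1$ and $\overline v_2$. Let $K_1,\dots,K_q$ be the classes. Then $q=O(1)$.

\begin{definition}[Profile]
A profile of $I^*$ consists of the leaders, the vector $r^*\in\mathbb Z^q$ with
$r^*_c=|K_c\cap I^*|$, and a number $P$ with $0\le P\le p(T\cap I^*)$. A set of items \emph{meets}
the profile if it has at least $r^*_c$ items of each class $K_c$ and its small items have total
profit at least $P$.
\end{definition}

For 2-D VBP we can compute the profile with $P=|T|$ directly. The only set that meets it is $I$.

\subsection{Fractional Structured Packing}

The \emph{mode-1 size} of a large item is $(\underline v_1,\overline v_2)$, and its
\emph{mode-2 size} is $(\overline v_1,\underline v_2)$. Both depend only on its class.

\begin{definition}[Pattern]
A pattern $C$ consists of a mode and a multiset of at most $k$ classes whose sizes in that mode
sum to at most $(1,1)$. We write $C_c$ for the multiplicity of class $K_c$. The \emph{free space}
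$f(C)$ is $(1,1)$ minus the sum of the sizes.
\end{definition}

There are $O(1)$ patterns. The empty multiset and every single class form patterns in both modes.
Let $x_C$ denote the number of bins with pattern $C$, and let $z_{iC}$ denote the fraction of the
small item $i$ that is placed in these bins. Let $X$ be the set of all $(x,z)\ge0$ such that
\[
\sum_{i\in T}z_{iC}\,v(i)\le x_Cf(C)\quad\forall C,\qquad
\sum_Cz_{iC}\le1\quad\forall i\in T,\qquad
\sum_{i\in T}\sum_Cp(i)z_{iC}\ge P.
\]
For $r\in\mathbb Z^q$, possibly with negative entries, the \emph{structured LP} is
\[
\LP(r)=\min\Big\{\sum_Cx_C:\ (x,z)\in X,\ \ \sum_CC_c\,x_C\ge r_c\ \ \forall c\Big\}.
\]
It is feasible and has polynomial size.

We now dualize the $q$ class constraints. For $w\in\mathbb R^q$, let $w(C)=\sum_cC_cw_c$. Define
\[
\Wcal=\{w\ge0:\ w(C)\le1\text{ for all patterns }C\},\qquad
\omega(w)=\min_{(x,z)\in X}\sum_C(1-w(C))\,x_C .
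\]
We call the elements of $\Wcal$ \emph{price vectors}, and we write $w_i=w_c$ for $i\in K_c$.
Since single classes are patterns, $\Wcal\subseteq[0,1]^q$. On $\Wcal$, the function $\omega$ is
nonnegative, concave and piecewise linear. For $w\ge0$ outside $\Wcal$, the minimization is
unbounded. So LP duality gives
\begin{equation}\label{eq:dual}
\LP(r)=\max_{w\in\Wcal}\big(\ip wr+\omega(w)\big).
\end{equation}

Consider a bin in the fixed packing of $I^*$, and let $O$ be its set of large items. The bin is
\emph{tight} if $v_1(O)>1-\delta$ and $v_2(O)>1-\delta$, and \emph{loose} otherwise.
Let $\Ocal$ be the family of the sets $O$ of the tight bins.

\begin{lemma}[Structural lemma]\label{lem:struct}
Every $w\in\Wcal$ has the following properties.
\begin{enumerate}
\item[(a)] If $S\subseteq L$ fits and $i\in S$, then $w_i\ge w(S)-1$.
\item[(b)] $\ip w{r^*}+\omega(w)\le(1+\delta)m+\sum_{O\in\Ocal}(w(O)-1)$.
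\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subseteq L$ be a set that fits and has $v_j(U)\le1-\delta$ for some $j$. Take the mode that
rounds coordinate $j$ up. Rounding adds at most $k\gamma=\delta^2\le\delta(1-v_j(U))$ to the total
in coordinate $j$, and it does not increase the total in the other coordinate. Hence the classes
of $U$ form a pattern $C_U$, and
\begin{equation}\label{eq:free}
f(C_U)\ge(1-\delta)\big((1,1)-v(U)\big).
\end{equation}

For (a), the item $i$ is large, so $U=S\setminus\{i\}$ is such a set. Therefore
$w(S)-w_i=w(C_U)\le1$.

For (b), we construct a point of $X$ that uses all small items of $I^*$. For a loose bin with
large items $U$, take one copy of $C_U$. By \eqref{eq:free}, it can hold a $1-\delta$ fraction of
each small item of that bin. The remaining fractions fit into $\delta$ copies of an empty
pattern. The small items of a tight bin have total size at most $(\delta,\delta)$, so they also
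fit into $\delta$ copies of an empty pattern. It follows that
\[
\omega(w)\le\delta m+\sum_{\text{loose bins}}(1-w(U)).
\]
Adding $\ip w{r^*}=w(L^*)$ gives the claim, because there are $m-|\Ocal|$ loose bins.
\end{proof}

\subsection{The Subroutines \texttt{complex-pack} and \texttt{unround}}

Patterns understate one coordinate of each item. The next lemma corrects this for an arbitrary
residual set, at a cost that is small compared with $m$.

\begin{lemma}\label{lem:pack}
Let $r\le r^*$ be an integer vector, and let $R\subseteq L$ contain exactly $\max(r_c,0)$ items of
each class $K_c$. In polynomial time we can pack $R$, together with small items of total profit
at least $P$, into $(1+2\delta)\LP(r)+4\delta m+O(1)$ bins.
\end{lemma}

\begin{proof}
The subroutine \texttt{complex-pack} computes an optimal solution $(x,z)$ of the structured LP
and opens $\lfloor x_C\rfloor+1$ bins for each pattern $C$. This gives $N\le\LP(r)+O(1)$ bins.
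A bin with pattern $C$ has $C_c$ \emph{slots} for class $K_c$, whose size is the size of that
class in the mode of $C$. There are enough slots to give each item of $R$ its own slot of its
class.

Spread the fractions $z_{iC}$ evenly over the bins with pattern $C$. This is a fractional
assignment of small items to the free spaces of the $N$ bins. Apply Lemma~\ref{lem:vertex}, and
pack the at most $2N$ items of $J_2$ into at most $2\delta N+1$ new bins.

The subroutine \texttt{unround} moves the large items into slots that can really hold them.
Fix a mode $j$ and a multiple $\theta\in[0,1]$ of $\gamma$. Let
$i_1\prec_j\dots\prec_j i_h$ be the items of $R$ that lie in mode-$j$ bins and have
$\overline v_{3-j}=\theta$. For each $a\le h-s$, move $i_a$ to the slot that was given to
$i_{a+s}$. Put each of the remaining at most $s$ items into a new bin.

Every $j$-group is a union of classes, and $|R\cap K_c|\le r^*_c$ for all $c$. So a $j$-group
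contains at most $s$ items of $R$. Therefore $i_{a+s}$ lies in a later $j$-group than $i_a$, and
its $j$-leader comes after $i_a$. This gives $v_j(i_a)\le\underline v_j(i_{a+s})$. We also have
$v_{3-j}(i_a)\le\theta$. Hence $i_a$ is no larger than its new slot in either coordinate, and
all bins are feasible for the true sizes.

There are $2(1/\gamma+1)\le4/\gamma$ pairs $(j,\theta)$. By \eqref{eq:s}, unrounding opens at most
$4s/\gamma\le4\delta m+O(1)$ bins.
\end{proof}

\section{Round-and-Approx with Local Search}

A \emph{partial packing} is a family $\Mcal$ of pairwise disjoint nonempty subsets of $L$, each of
which fits into a bin with its true sizes. Its \emph{residual demand} $r(\Mcal)$ is given by
\[
r_c(\Mcal)=r^*_c-\sum_{S\in\Mcal}|S\cap K_c|.
\]
We use the constants
\[
b=\frac76+\delta,\qquad \ell=\frac k\delta,\qquad t=k^{2\ell},\qquad \mu=\frac{2k^4t^2}{\delta}.
\]
The \emph{smoothed LP value} $\Phi$ and the \emph{potential} $\Psi$ are
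\begin{equation}\label{eq:phi}
\Phi(r)=\max_{w\in\Wcal}\big(\ip wr+\omega(w)-\mu\|w\|^2\big),\qquad
\Psi(\Mcal)=b\,|\Mcal|+\Phi(r(\Mcal)).
\end{equation}
Since $0\in\Wcal\subseteq[0,1]^q$, equation \eqref{eq:dual} gives
\begin{equation}\label{eq:close}
0\le\Phi(r)\le\LP(r)\le\Phi(r)+\mu q.
\end{equation}
A \emph{move} removes at most $kt$ sets from $\Mcal$ and then adds at most $t$ sets, so that the
result is again a partial packing. Algorithm~\ref{alg} states the whole procedure.

\begin{algorithm}[ht]
\caption{\texttt{search-pack}: packs a set of items that meets a given profile.}\label{alg}
\begin{algorithmic}[1]
\State Form the classes and the patterns from the profile. \Comment{\texttt{round}}
\State $\Mcal=\emptyset$
\While{some move decreases $\Psi(\Mcal)$ by at least $\delta/2$}
  \State Apply that move to $\Mcal$.
\EndWhile
\State Pack each set of $\Mcal$ into its own bin.
\State Let $R$ contain $\max(r_c(\Mcal),0)$ unpacked items of each class $K_c$.
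\State Pack $R$ and the small items by Lemma~\ref{lem:pack}.
  \Comment{\texttt{complex-pack}, \texttt{unround}}
\end{algorithmic}
\end{algorithm}

The set $R$ exists because $|K_c|\ge r^*_c$, and the packed items meet the profile.

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg} runs in polynomial time.
\end{lemma}

\begin{proof}
Replace the LP that defines $\omega(w)$ by its dual, whose constraints are jointly linear in $w$
and the dual variables. Then $\Phi(r)$ is the maximum of a concave quadratic function over a
rational polyhedron of polynomial size. Such a maximum can be computed exactly in polynomial
time \cite{KTK80}. There are $n^{O(kt)}$ moves to try in each iteration. Finally,
$\Psi(\emptyset)\le\LP(r^*)\le n$ and $\Psi\ge0$, so there are at most $2n/\delta$ iterations.
\end{proof}

\subsection{Prices at a Local Optimum}

From now on, $\Mcal$ is the final partial packing, $r=r(\Mcal)$, and $w$ is the price vector that
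attains $\Phi(r)$.

\begin{lemma}\label{lem:smooth}
For every $\Delta\in\mathbb Z^q$, we have
$\Phi(r+\Delta)\le\Phi(r)+\ip w\Delta+\|\Delta\|^2/(4\mu)$.
\end{lemma}

\begin{proof}
Let $F(w')=\ip{w'}r+\omega(w')-\mu\|w'\|^2$. For $w'\in\Wcal$ and $0<\alpha<1$, the optimality of
$w$ and the concavity of $\omega$ give
\[
F(w)\ge F((1-\alpha)w+\alpha w')\ge(1-\alpha)F(w)+\alpha F(w')+\mu\alpha(1-\alpha)\|w'-w\|^2 .
\]
Rearranging and letting $\alpha\to0$ yields $F(w')\le\Phi(r)-\mu\|w'-w\|^2$. Therefore
\[
F(w')+\ip{w'}\Delta\le\Phi(r)+\ip w\Delta+\|w'-w\|\,\|\Delta\|-\mu\|w'-w\|^2 .
\]
The last two terms sum to at most $\|\Delta\|^2/(4\mu)$. Now maximize over $w'$.
\end{proof}

The \emph{conflict graph} is the simple bipartite graph with sides $\Ocal$ and $\Mcal$ in which
$O\in\Ocal$ and $S\in\Mcal$ are adjacent if they share an item. A set that belongs to both
families appears once on each side. All degrees are at most $k$. We write $N(\cdot)$ for
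neighborhoods, and we give the vertices the weights
\[
u(S)=w(S)-\frac76\quad(S\in\Mcal),\qquad u(O)=w(O)-\frac76-2\delta\quad(O\in\Ocal).
\]
The weight of a set of vertices is the sum of their weights.

\begin{lemma}\label{lem:local}
We have $0\le u(S)\le1$ for all $S\in\Mcal$. Moreover, $u(A)\le u(N(A))$ for all
$A\subseteq\Ocal$ with $|A|\le t$.
\end{lemma}

\begin{proof}
Consider a move that removes a family $D$ and adds a family $A$. It changes the residual demand by
a vector $\Delta$ with $\|\Delta\|\le k(kt+t)\le2k^2t$, so $\|\Delta\|^2/(4\mu)\le\delta/2$.
The move decreases $\Psi$ by less than $\delta/2$. Hence Lemma~\ref{lem:smooth} gives
\begin{equation}\label{eq:move}
\sum_{O\in A}(w(O)-b)-\sum_{S\in D}(w(S)-b)<\delta .
\end{equation}
Taking $A=\emptyset$ and $D=\{S\}$ shows that $w(S)>b-\delta=7/6$. Lemma~\ref{lem:struct}(a) shows
that $w(S)\le2$. This proves the first claim.

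The second claim is trivial for $A=\emptyset$. Otherwise, removing $D=N(A)$ and adding $A$ is a
move. By \eqref{eq:move},
\[
u(A)\le\sum_{O\in A}(w(O)-b)-\delta<\sum_{S\in N(A)}(w(S)-b)\le u(N(A)).\qedhere
\]
\end{proof}

\subsection{A Certificate of Local Optimality}

We next condense the inequalities of Lemma~\ref{lem:local} into one condition per vertex.
Each $S\in\Mcal$ divides its weight into amounts $a(O,S)$, which are reserved for single
neighbors, and a remainder $\sigma_S$, which all its neighbors may use. Each $O\in\Ocal$ is then
almost paid for, even without the largest remainder next to it. The proof uses computation trees,
as in the analysis of message-passing algorithms (see, e.g., \cite{BSS08}).

\begin{lemma}\label{lem:cert}
There are nonnegative numbers $a(O,S)$ for the edges, $\sigma_S$ for $S\in\Mcal$, and $\xi_O$ for
$O\in\Ocal$, such that $\sum_O\xi_O\le\delta|\Ocal|$ and
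\begin{align}
u(S)&=\sigma_S+\sum_{O\in N(S)}a(O,S)&&\forall S\in\Mcal,\label{eq:certS}\\
u(O)&\le\xi_O+\sum_{S\in N(O)}\big(a(O,S)+\sigma_S\big)-\max_{S\in N(O)}\sigma_S
&&\forall O\in\Ocal.\label{eq:certO}
\end{align}
Here the maximum over an empty set is $0$.
\end{lemma}

\begin{proof}
For every edge, let $a^0(O,S)=0$ and
\begin{equation}\label{eq:rec}
a^{\lambda+1}(O,S)=\max\bigg\{0,\ u(O)-\sum_{S'\in N(O)\setminus\{S\}}
\Big(u(S')-\sum_{O'\in N(S')\setminus\{O\}}a^\lambda(O',S')\Big)\bigg\}.
\end{equation}
The right-hand side is nondecreasing in $a^\lambda$, so $a^0\le a^1\le a^2\le\cdots$. We claim that
\begin{equation}\label{eq:claim}
\sum_{O\in N(S)}a^\lambda(O,S)\le u(S)\qquad\text{for all }S\in\Mcal\text{ and }\lambda\le\ell .
\end{equation}

To prove this, we unfold the recursion into a tree whose nodes are labeled by vertices of the
conflict graph. Nodes with labels in $\Mcal$ also carry a counter. The root has label $S$ and
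counter $\lambda$. A node with label $S'\in\Mcal$ and counter $\lambda'$ has one child for each
$O'\in N(S')$ that has $a^{\lambda'}(O',S')>0$ and is not the label of its parent. This child in
turn has one child, with counter $\lambda'-1$, for each vertex in $N(O')\setminus\{S'\}$.

Let $\nu(Y)$ be the number of nodes with label $Y$. By \eqref{eq:rec} and induction from the
leaves,
\begin{equation}\label{eq:tree}
\sum_{O\in N(S)}a^\lambda(O,S)-u(S)
=\sum_{O'\in\Ocal}\nu(O')u(O')-\sum_{S'\in\Mcal}\nu(S')u(S').
\end{equation}
At most $k+k^3+\dots+k^{2\ell-1}\le t$ nodes have labels in $\Ocal$.

Let $O'$ and $S'$ be adjacent in the conflict graph. Every node with label $O'$ has a tree
neighbor with label $S'$, and every node with label $S'$ has at most one tree neighbor with label
$O'$. Thus $\nu(S')\ge\nu(O')$. For $j\ge1$, let $A_j=\{O'\in\Ocal:\nu(O')\ge j\}$ and
$D_j=\{S'\in\Mcal:\nu(S')\ge j\}$. Then $|A_j|\le t$ and $N(A_j)\subseteq D_j$, so
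$u(A_j)\le u(D_j)$ by Lemma~\ref{lem:local}. The right-hand side of \eqref{eq:tree} equals
$\sum_j(u(A_j)-u(D_j))\le0$. This proves \eqref{eq:claim}.

In particular, $a^\ell\le1$ on every edge. There are at most $k|\Ocal|$ edges. So for some
$\lambda<\ell$, the sum of $a^{\lambda+1}-a^\lambda$ over all edges is at most
$k|\Ocal|/\ell=\delta|\Ocal|$. Let $a=a^\lambda$, and define $\sigma_S$ by \eqref{eq:certS}.
It is nonnegative by \eqref{eq:claim}.

If $O$ has no neighbor, then $u(O)\le0$ by Lemma~\ref{lem:local}, and we set $\xi_O=0$.
Otherwise, let $S$ be a neighbor with the largest $\sigma_S$, and set
$\xi_O=a^{\lambda+1}(O,S)-a(O,S)$. The term for $S'$ in \eqref{eq:rec} equals
$\sigma_{S'}+a(O,S')$. Therefore
\[
\xi_O+a(O,S)\ge u(O)-\sum_{S'\in N(O)\setminus\{S\}}\big(\sigma_{S'}+a(O,S')\big),
\]
which is \eqref{eq:certO}.
\end{proof}

\subsection{Charging the Savings}

We now compare the savings of $\Mcal$ with those of the tight bins.

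\begin{lemma}\label{lem:charge}
$\displaystyle\sum_{S\in\Mcal}(w(S)-1)\ \ge\ \sum_{O\in\Ocal}(w(O)-1)
-\Big(\frac16+3\delta\Big)|\Ocal|$.
\end{lemma}

\begin{proof}
For each edge $(O,S)$, choose an item $i\in O\cap S$ as its \emph{representative}, and put
$a_i=a(O,S)$. Distinct edges have distinct representatives. Put $a_i=0$ for all other large items.
For $i\in S\in\Mcal$, let
\[
y_i=w_i-a_i-\frac16 .
\]
By Lemma~\ref{lem:struct}(a) and \eqref{eq:certS}, we have
$w_i\ge u(S)+1/6\ge\sigma_S+a_i+1/6$. Hence
\begin{equation}\label{eq:y}
y_i\ge\sigma_S .
\end{equation}
If $\sigma_S>0$, define
\[
\chi_i=\frac{y_i\,\sigma_S}{y_i+\sigma_S}.
\]
Put $\chi_i=0$ if $\sigma_S=0$ or if $i$ lies in no set of $\Mcal$. We call $a_i+\chi_i$ the
\emph{share} of $i$. Shares are nonnegative, and they vanish outside the sets of $\Mcal$.

\medskip\noindent\textbf{Step 1: the shares in $S\in\Mcal$ sum to at most $w(S)-1$.}
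By \eqref{eq:certS}, we have $w(S)-1=\sum_{i\in S}a_i+\sigma_S+1/6$. So we must show that
$\sum_{i\in S}\chi_i\le\sigma_S+1/6$, and we may assume that $\sigma_S>0$. Let $h=|S|$,
$\tau=6\sigma_S$ and $Y=6\sum_{i\in S}y_i$. By \eqref{eq:certS} and \eqref{eq:y},
\begin{equation}\label{eq:Y}
Y=\tau+7-h\qquad\text{and}\qquad Y\ge h\tau .
\end{equation}
Since $\tau>0$, this forces $h\le6$. The function $y\mapsto y\sigma_S/(y+\sigma_S)$ is concave for
$y\ge0$, so
\[
6\sum_{i\in S}\chi_i\le\frac{hY\tau}{Y+h\tau}.
\]
The right-hand side is at most $\tau+1$ if and only if
\[
(\tau+1)(Y+h\tau)-hY\tau=\tau^2+\big(8-h(7-h)\big)\tau+7-h
\]
is nonnegative. For $h=1,\dots,6$, this polynomial is, respectively,
\[
(\tau+1)^2+5,\quad(\tau-1)^2+4,\quad(\tau-2)^2,\quad(\tau-1)(\tau-3),\quad
(\tau-1)^2+1,\quad(\tau+1)^2 .
\]
Only the case $h=4$ needs an argument. There \eqref{eq:Y} gives $\tau+3\ge4\tau$, so $\tau\le1$
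and the product is nonnegative.

\medskip\noindent\textbf{Step 2: the shares in $O\in\Ocal$ sum to at least $u(O)-\xi_O$.}
Let
\[
g=u(O)-\xi_O-\sum_{i\in O}a_i\qquad\text{and}\qquad Z=\sum_{S\in N(O)}\sigma_S .
\]
We must show that $\sum_{i\in O}\chi_i\ge g$, and we may assume that $g>0$. By \eqref{eq:certO},
we have $Z>0$ and $g+\sigma_S\le Z$ for every $S\in N(O)$. Let $i$ be the representative of the
edge $(O,S)$. Lemma~\ref{lem:struct}(a), applied to $O$, gives $y_i\ge w(O)-7/6-a_i\ge g$.
Since $\chi_i$ is nondecreasing in $y_i$,
\[
\chi_i\ge\frac{g\,\sigma_S}{g+\sigma_S}\ge\frac{g\,\sigma_S}{Z}.
\]
Summing over $S\in N(O)$ gives $\sum_{i\in O}\chi_i\ge g$.

\medskip
The sets in $\Ocal$ are disjoint, so the two steps imply
\[
\sum_{S\in\Mcal}(w(S)-1)\ge\sum_{i\in L}(a_i+\chi_i)\ge\sum_{O\in\Ocal}(u(O)-\xi_O).
\]
The lemma follows from $u(O)=w(O)-1-(1/6+2\delta)$ and $\sum_O\xi_O\le\delta|\Ocal|$.
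\end{proof}

\subsection{AAR of \texttt{search-pack}}

\begin{theorem}\label{thm:main}
Given a profile of a set $I^*$ that can be packed into $m$ bins, Algorithm~\ref{alg} runs in
polynomial time and packs a set that meets the profile into at most $(7/6+15\delta)m+O(1)$ bins.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:time} bounds the running time. For the number of bins, we have
\begin{align*}
|\Mcal|+\LP(r)
&\le|\Mcal|+\ip wr+\omega(w)+\mu q
  &&\text{by \eqref{eq:phi} and \eqref{eq:close}}\\
&=\ip w{r^*}+\omega(w)-\sum_{S\in\Mcal}(w(S)-1)+\mu q
  &&\text{since $r=r(\Mcal)$}\\
&\le(1+\delta)m+\Big(\frac16+3\delta\Big)|\Ocal|+\mu q
  &&\text{by Lemmas \ref{lem:struct}(b) and \ref{lem:charge}}\\
&\le\Big(\frac76+4\delta\Big)m+O(1).
\end{align*}
By Lemma~\ref{lem:pack}, the algorithm uses at most
\[
(1+2\delta)\Big(\frac76+4\delta\Big)m+4\delta m+O(1)\le\Big(\frac76+15\delta\Big)m+O(1)
\]
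bins, where we used $\delta\le1/2$.
\end{proof}

Theorem~\ref{thm:bp} follows by taking $I^*=I$, $m=\opt(I)$, unit profits, $P=|T|$ and
$\delta\le\eps/15$.

\section{Algorithm for Multiple Knapsack}\label{sec:ks}

For 2-D VMK we guess the profile of an optimal solution and use the colors to record profits.

\begin{proof}[Proof of Theorem~\ref{thm:ks}]
Let $J^*$ be an optimal set of items. We may assume that $m\le n$. We may also assume that $m$
exceeds a constant $m_0$ that depends on $\delta$, because Lemma~\ref{lem:few} in
Appendix~\ref{app} handles the other case.

Let $H$ consist of the $\lceil\delta m\rceil$ most profitable items of the instance, and let $p_0$
be the smallest profit in $H$. Give each item of $H$ its own bin and remove it from the instance.
Also remove all large items with profit at most $\delta^2p_0/k$. The set $J^*$ has at most $km$
such items, and their total profit is at most $\delta^2mp_0\le\delta p(H)$. Let $I^*$ be what
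remains of $J^*$. Then
\[
p(J^*)\le(1+\delta)\big(p(H)+p(I^*)\big).
\]

Give each remaining large item $i$ the color $\lfloor\log_{1+\delta}p(i)\rfloor$. These profits
lie in $(\delta^2p_0/k,\,p_0]$, so there are $O(1)$ colors. Guess the leaders and the vector $r^*$
of $I^*$. Also guess a number $P$, equal to $0$ or to a power of $1+\delta$, such that
$P\le p(T\cap I^*)\le(1+\delta)P$. There are polynomially many guesses. Run Algorithm~\ref{alg}
on each of them, and discard any run that fails, exceeds the time bound, or returns an infeasible
packing.

For the correct guess, every set that meets the profile has profit at least $p(I^*)/(1+\delta)$.
Together with $H$, we therefore pack a profit of at least $p(J^*)/(1+\delta)^2$.
By Theorem~\ref{thm:main}, this takes at most $(7/6+16\delta)m+O(1)$ bins, which is at most
$(7/6+17\delta)m$ if $m_0$ is large enough. Keep the $m$ most profitable bins, and return the best
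result over all guesses. Its profit is at least
\[
\frac{p(J^*)}{(1+\delta)^2\,(7/6+17\delta)},
\]
which is at least $(6/7-\eps)\,p(J^*)$ for small enough $\delta$.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:vertex}]
Use a variable $z_{ij}\ge0$ for each $i\in J$ and $j\in\{0,1,\dots,N\}$, where $j=0$ stands for
leaving the item out. Impose $\sum_jz_{ij}=1$ for each item and the $2N$ capacity constraints, and
maximize the profit assigned to bins $1,\dots,N$. An optimal vertex has profit at least $P$ and at
most $|J|+2N$ positive variables. Every item has a positive variable, so at most $2N$ items have
more than one. Let $J_2$ be the set of these items, and let $J_1$ be the set of items that are
assigned entirely to one of the bins $1,\dots,N$.
\end{proof}

The next lemma follows the method of Frieze and Clarke \cite{FC84}.

\begin{lemma}\label{lem:few}
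For constant $m$ and $\delta$, 2-D VMK has a deterministic polynomial-time
$(1-\delta)$-approximation algorithm.
\end{lemma}

\begin{proof}
If an optimal solution has at most $2m/\delta$ items, we find it by enumeration. Otherwise, guess
its $2m/\delta$ most profitable items and their bins, and let $p_1$ be the smallest of their
profits. Apply Lemma~\ref{lem:vertex} to the remaining capacities and to all other items of profit
at most $p_1$. Discarding $J_2$ loses at most $2mp_1$, which is at most a $\delta$ fraction of the
profit of the guessed items.
\end{proof}

\end{document}
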